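\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title[Breakdown of rotationally symmetric Boltzmann flows]{Breakdown of rotationally symmetric solutions of the Boltzmann equation requires implosion at the centre}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study spherically and cylindrically symmetric solutions of the cutoff Boltzmann equation, for hard spheres and very hard potentials, with data of arbitrary size. We prove that a bounded solution can break down only if its inverse mean free path, maximized over time, fails to be integrable along a radius at the centre or the axis. For hard spheres this is a scale invariant condition on the mass density alone. No a priori bound is assumed away from the centre. We also prove that solutions are global once an arbitrarily small diffusely reflecting or evaporating core is placed at the centre. This includes the kernels for which implosion in the whole space is known. The proof combines a weighted $L^q$ estimate for the gain term, in which only transversal collisions between comparable particles survive, with a count of the crossings of spherical shells. The Carleman representation then gives pointwise polynomial and Maxwellian upper bounds.
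\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

This paper asks where, and in which quantity, a large rotationally symmetric solution of the spatially inhomogeneous Boltzmann equation can first become singular. For some collision kernels such solutions are now known to implode at the origin \cite{JSWZZ}. We show that they cannot break down unless a macroscopic density blows up there.

\subsection{Boltzmann equation with rotational symmetry}
Let $d\in\{2,3\}$, and let $\Omega$ be either $\R^d$ or an exterior domain $\{x\in\R^d:|x|>R_0\}$ with $R_0>0$. Velocities lie in $\R^3$, and we put $\bar v=(v_1,\dots,v_d)$. Thus $d=2$ describes a three dimensional flow which does not depend on $x_3$. The equation is
\begin{equation}\label{BE}
\partial_tf+\bar v\cdot\nabla_xf=Q^+(f,f)-fLf,\qquad f(0,x,v)=f_0(x,v),
\end{equation}
where
\[
Q^+(g,h)(v)=\int_{\R^3\times\Sp^2}B\,g(w')h(v')\,d\sigma dw,\qquad Lf(v)=\int_{\R^3\times\Sp^2}B\,f(w)\,d\sigma dw,
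\]
and
\[
v'=\frac{v+w}2+\frac{|v-w|}2\sigma,\qquad w'=\frac{v+w}2-\frac{|v-w|}2\sigma .
\]
A function of $(x,v)$ is called \emph{symmetric} if it is invariant under $(x,v)\mapsto(Ox,Ov)$ for all $O\in SO(d)$. When $d=2$ the rotation acts on $\bar v$ and fixes $v_3$, so swirl and axial flow are allowed. The radial velocity is $v_r=\bar v\cdot x/|x|$.

In the exterior case we impose, for $|x|=R_0$ and $v_r>0$,
\begin{equation}\label{BC}
f=M(x,v)\,j+G(x,v),\qquad j=\int_{w_r<0}f(t,x,w)|w_r|\,dw .
\end{equation}
Here $M,G\ge0$ are given symmetric functions, and $\kappa_0=\int_{v_r>0}Mv_r\,dv\le1$. This covers diffuse reflection at any temperature, evaporation and condensation, and a rotating cylinder.

\subsection{Notation}
\begin{itemize}
\item All functions are Borel measurable. We write $\br v=(1+|v|^2)^{1/2}$ and
\[
\|f\|_l=\sup\br v^l|f|,\qquad m_l[f]=\int_{\R^3}|f|\br v^l\,dv .
\]
The supremum is over $v$, and also over $x$ if $f$ depends on $x$. For a symmetric solution, $m_l(t,r)$ denotes $m_l[f(t,x,\cdot)]$ at $|x|=r$.
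\item We put $\T=\partial_t+\bar v\cdot\nabla_x$. The sets $\Gamma_\pm=\{|x|=R_0,\ \pm v_r>0\}$ carry the measure $|v_r|\,dS(x)dv$. If $\Omega=\R^d$, all boundary terms are to be omitted.
\item The backward exit time is $t_b(x,v)=\inf\{\tau\ge0:x-\tau\bar v\notin\overline\Omega\}$. Since the obstacle is convex, $t_b=\infty$ on $\Gamma_-$.
\item The equation $\T u+\nu u=S$ is understood in Duhamel's form, at every point:
\begin{equation}\label{duhamel}
u(t,x,v)=u^{\rm in}e^{-\int_0^{t\wedge t_b}\nu}+\int_0^{t\wedge t_b}e^{-\int_0^\tau\nu}\,S(t-\tau,x-\tau\bar v,v)\,d\tau .
\end{equation}
Here $\nu$ is integrated along the backward characteristic, and $u^{\rm in}$ is the initial value (if $t\le t_b$) or the boundary value (if $t>t_b$) at its foot. A \emph{solution} on $[0,T)$ is a function $f\ge0$ which satisfies \eqref{BE} and \eqref{BC} in this sense, with $\|f(t)\|_k$ locally bounded on $[0,T)$. The exponent $k$ is fixed in \eqref{data} below.
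\item The letter $C$ denotes constants which may change from line to line. Unless we say otherwise they do not depend on $\sup_t\|f(t)\|_k$.
\end{itemize}
We will often use Green's inequality, which follows by integrating along characteristics. If $u\ge0$ is absolutely continuous on characteristics and $\T u\le S_+-S_-$ with $S_\pm\ge0$, then
\begin{equation}\label{green}
\iint u(t_1)+\int_{t_0}^{t_1}\Big(\int_{\Gamma_-}u+\iint S_-\Big)dt\le\iint u(t_0)+\int_{t_0}^{t_1}\Big(\int_{\Gamma_+}u+\iint S_+\Big)dt .
\end{equation}
For $u$ of either sign with $\T u=S_+-S_-$, equality holds when all terms are integrable.

\subsection{Maxwellians and relative entropy}
Fix $c_0,\beta>0$ and $\beta'\ge0$, and define
\[
\mu=c_0e^{-\beta|v|^2-\beta'|x|},\qquad \eta=f\log\frac f\mu-f+\mu,\qquad H(f)=\int_\Omega\int_{\R^3}\eta\,dvdx .
\]
The choice $\beta'=0$ describes a gas in equilibrium at infinity. The choice $\beta'>0$ describes a cloud of finite mass in vacuum.

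\subsection{Main results}

\subsubsection{Hypotheses on the kernel and the data}
We assume that
\begin{equation}\label{kernel}
B=|v-w|^\gamma\,b\Big(\frac{v-w}{|v-w|}\cdot\sigma\Big),\qquad1\le\gamma\le2,\qquad 0\le b\in L^\infty,\qquad\int_{\Sp^2}b\,d\sigma=1 .
\end{equation}
Hard spheres correspond to $\gamma=1$ and constant $b$. Replacing $b$ by its even part does not change \eqref{BE}, so we take $b$ even. The normalization is obtained by multiplying $f$ by a constant, so the Knudsen number is arbitrary.

We assume that $f_0\ge0$ is symmetric and that, for some $k\ge k_0$,
\begin{equation}\label{data}
\|f_0\|_k+\|M\|_k+\|G\|_k<\infty,\qquad H(f_0)<\infty .
\end{equation}
The number $k_0$ depends only on $\|b\|_{L^\infty}$. No smallness and no lower bound is imposed. By Proposition \ref{local} there is a unique maximal solution $f$ on an interval $[0,T_*)$, and it is symmetric.

\begin{theorem}{\bf[Breakdown requires implosion at the centre]}\label{centre}
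Let $\Omega=\R^d$, and assume \eqref{kernel} and \eqref{data}. If $T_*<\infty$, then for every $R>0$ we have both
\begin{equation}\label{crit}
\int_0^R\esssup_{0<t<T_*}m_{\gamma-1}(t,r)\,dr=\infty\qquad\text{and}\qquad\int_0^{T_*}\esssup_{0<r<R}m_\gamma(t,r)\,dt=\infty .
\end{equation}
\end{theorem}

The moment $m_{\gamma-1}$ measures the inverse mean free path, and $m_\gamma$ measures the collision frequency. For hard spheres $m_{\gamma-1}$ is the mass density $\rho$. A symmetric hard sphere flow therefore continues as long as $\rho(t,x)\le C|x|^{-\theta}$ in some neighbourhood of the centre, for some $\theta<1$.

When the centre is removed, no condition remains.

\begin{theorem}{\bf[Global solutions outside a ball or a cylinder]}\label{exterior}
Let $\Omega=\{|x|>R_0\}$ with any $R_0>0$, and assume \eqref{kernel} and \eqref{data}. Then $T_*=\infty$. In particular $\sup_{t\le T}\|f(t)\|_k<\infty$ for every $T<\infty$.
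\end{theorem}

In both cases Gaussian tails persist for as long as the solution does.

\begin{theorem}{\bf[Maxwellian upper bound]}\label{maxwell}
Assume \eqref{kernel} and \eqref{data}, and suppose that $f_0,M,G\le Ce^{-\alpha_0|v|^2}$ with $\alpha_0>0$. Then for every $T<T_*$ there are $C_T,\alpha_T>0$ such that $f\le C_Te^{-\alpha_T|v|^2}$ for $0\le t\le T$.
\end{theorem}

Equation \eqref{BE} is invariant under $f\mapsto\lambda\ell^{2+\gamma}f(\lambda t/\ell,\lambda x,\ell v)$. Both integrals in \eqref{crit} are critical for these scalings, once $\br v$ is replaced by $|v|$. The first one also matches the known singularities. The solutions of \cite{JSWZZ} follow an isentropic Euler implosion with a similarity exponent $\mathfrak r$. At the collapse time its local Maxwellian has $m_{\gamma-1}\approx|x|^{-(2+\gamma)(\mathfrak r-1)}$. This fails to be integrable in $|x|$ exactly when $\mathfrak r\ge\frac{3+\gamma}{2+\gamma}$, and the construction in \cite{JSWZZ} requires $\mathfrak r>\frac{3+\gamma}{2+\gamma}$. We do not decide whether hard spheres can implode, and we do not treat $\gamma<1$.

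Our strategy is to propagate a weighted $L^q$ norm of $f$. The loss term damps this norm. We show that it absorbs the gain term, except for collisions whose relative velocity has a substantial radial component. By symmetry, such a collision can be viewed as a transversal crossing of two spherical shells of particles, and two freely moving shells cross at most twice. Three difficulties have to be overcome.
\begin{itemize}
\item A crossing at radius $r$ produces collisions in proportion to $r^{1-d}$. The count is therefore useless near the centre, where we only know a low moment of $f$.
\item For $\gamma>1$ the number of collisions per crossing grows with the speed. Moreover a fast particle crosses a large amount of gas in a short time.
\item Diffuse reflection can increase a weighted $L^q$ norm by a large factor.
\end{itemize}
All three are handled by one inequality, Proposition \ref{gain}. With $W=f^{q-1}\br v^{qs}$, and up to lower order terms, it reads
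\begin{multline*}
\int\varphi W Q^+(f,f)\,dv\le\frac12\int WfLf\,dv\\
+C\iint_{\br v\approx\br w}f(v)f(w)\min\{W(v),W(w)\}\br w^{\gamma-1}|v_r-w_r|\,dvdw .
\end{multline*}
Only comparable speeds appear on the right, so fast particles only need to be counted against other fast particles, which are rare. The minimum lets us decompose the last term into level sets of $W$. Near the centre it also lets us attach the weight $W$ to the particle with the larger radial speed. Finally, the multiplier $\varphi$ is almost arbitrary. We use it to create damping near the centre or at the wall.

\subsection{Earlier work}
Pointwise bounds for the spatially homogeneous equation go back to Carleman \cite{Car} and Arkeryd \cite{Ark}, who bounded $Q^+$ by integrals of $f$ over planes. Maxwellian upper bounds were proved by Gamba, Panferov and Villani \cite{GPV}. For $L^q$ estimates of the gain term we refer to \cite{MV,ACG}.

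For large inhomogeneous data, DiPerna and Lions \cite{DL} constructed renormalized solutions; see \cite{AC,Mis} for problems with walls. These solutions are not known to be bounded. Continuation criteria are available in terms of a weighted $L^1_tL^\infty_{x,v}$ norm \cite{GHS} or a weighted $L^1_vL^\infty_x$ norm \cite{HJKLP}. Without angular cutoff, bounds on the hydrodynamic fields suffice \cite{IS}. Each of these criteria assumes a bound in the whole spatial domain. In the other direction, Jiang, Shao, Wei, Zhang and Zhou \cite{JSWZZ} treated \eqref{kernel} with constant $b$ and $\sqrt3<\gamma\le2$. They constructed smooth spherically symmetric solutions of finite relative entropy whose density blows up at the origin. This followed the work \cite{BCGJVY} on the Landau equation.

In one space dimension, interaction functionals were introduced by Bony \cite{Bony} for discrete velocities, and were adapted to the Boltzmann equation by Cercignani \cite{Cer}. Strong solutions for truncated kernels were obtained in \cite{BCP,Wyn}. The work closest to ours is that of Zhu \cite{Zhu}. He proves global pointwise bounds for planar hard sphere flows on the line and the circle, and remarks that his estimate extends to $1\le\gamma\le2$. The principle that the gain term is controlled by the loss term plus a one-component flux appears there in a pointwise form. We also borrow from \cite{Zhu} the device of truncating $f$ at a wider Maxwellian. His argument needs a bound on the total number of collisions, which he derives from the entropy dissipation. Our $L^q$ inequality closes on itself and needs no such bound.

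Between rotating cylinders, large stationary $L^1$ solutions were found in \cite{AN}, and the perturbative problem was studied in \cite{DWW}. Theorem \ref{centre} is a collisional counterpart of the theorem of Rein, Rendall and Schaeffer \cite{RRS} that a first singularity of the spherically symmetric Einstein--Vlasov system must occur at the centre.

\subsection{Outline of the article}
Section \ref{prelim} contains the local theory and the entropy bound. Section \ref{sgain} proves the estimates for $Q^+$. In Section \ref{ssol} we count crossings and propagate the $L^q$ norm. Theorems \ref{centre} and \ref{exterior} are proved in Section \ref{supper}, and Theorem \ref{maxwell} in Section \ref{smax}.

\section{Preliminary estimates}\label{prelim}

We use the Carleman representation \cite{Car} (see also \cite{GPV}) in the following form, in which $b$ has been replaced by its supremum.

\begin{lemma}\label{carleman}
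For every $\Psi\ge0$ and every $v\in\R^3$,
\[
\int B\,\Psi(v',w')\,d\sigma dw\le4\|b\|_{L^\infty}\int_{\R^3}\frac{dw'}{|v-w'|}\int_{(v'-v)\perp(w'-v)}|v'-w'|^{\gamma-1}\Psi(v',w')\,d\pi(v'),
\]
where $d\pi$ is the area measure on the plane.
\end{lemma}

Let $k\ge12$. Define $Q_1(g,h)$ by restricting the integral $Q^+(g,h)$ to $\br{w'}\le\br v/k$. Define $Q_2(g,h)$ by restricting it to $\min\{\br{v'},\br{w'}\}>\br v/k$. Since $\br v^2\le\br{v'}^2+\br{w'}^2$ and $b$ is even,
\[
Q^+(f,f)=2Q_1(f,f)+Q_2(f,f).
\]
The next estimate is of a well known type; compare \cite{Ark} and \cite[Lemma 4.1]{Zhu}.

\begin{lemma}\label{pointwise}
If $k_0$ is large enough, then for $k\ge k_0$, $l\in\{k-2,k\}$ and $g,h\ge0$,
\[
\br v^lQ_1(g,h)\le\tfrac18\|h\|_l\,Lg,\qquad \br v^lQ_2(g,h)\le C_k\big(\|h\|_l\,m_\gamma[g]+\|g\|_l\,m_\gamma[h]\big).
\]
In particular,
\begin{equation}\label{barrier}
\br v^kQ^+(f,f)\le\|f\|_k\big(\tfrac14Lf+2C_k\,m_\gamma[f]\big).
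\end{equation}
\end{lemma}

\begin{proof}
Let $\br{w'}\le\br v/k$, so that $\br v/2\le|v-w'|\le2\br v$. Write $v'=v+z$ with $z\perp v-w'$. Then $z\cdot v=z\cdot w'$, and hence
\[
\br{v'}^2\ge(1-\tfrac1k)(\br v^2+|z|^2),\qquad|v'-w'|^2\le4(\br v^2+|z|^2).
\]
With an absolute constant $C$, the integral of $\br{v'}^{-l}|v'-w'|^{\gamma-1}$ over the plane is thus at most $Ck^{-1}\br v^{\gamma+1-l}$. Lemma \ref{carleman} gives $\br v^lQ_1(g,h)\le Ck^{-1}\|b\|_{L^\infty}\|h\|_lLg$, which proves the first bound.

For $Q_2$, consider first the part where $|v'-v|\le|w'-v|$. There $v'$ ranges over a disc of radius $|v-w'|$, and $|v'-w'|\le2|v-w'|\le4k\br{w'}$. Also $h(v')\le k^l\br v^{-l}\|h\|_l$. By Lemma \ref{carleman} this part is at most $C_k\br v^{-l}\|h\|_lm_\gamma[g]$. In the other part we exchange the roles of $v'$ and $w'$.
\end{proof}

\begin{proposition}\label{local}
Under \eqref{kernel} and \eqref{data} there is a unique maximal solution on an interval $[0,T_*)$. It is symmetric. If $T_*<\infty$, then $\|f(t)\|_k$ is unbounded on $[0,T_*)$.
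\end{proposition}

\begin{proof}
Consider first the linear problem $\T u+\nu u=S$, with initial value $u_0$, and with \eqref{BC} where $G$ is replaced by some $\tilde G$. It is solved explicitly by \eqref{duhamel}, because $t_b=\infty$ on $\Gamma_-$. Suppose that $0\le\nu\le a_0\br v^2$ and $\br v^l|S|\le a_1\nu+a_2$, with $l\in\{k-2,k\}$. Then the wall flux of $u$ is at most $C\|u_0\|_l+Ct(a_0a_1+a_2)$ in absolute value. Since $\int\nu e^{-\int\nu}d\tau\le1$, we get
\begin{equation}\label{linear}
\|u(t)\|_l\le C_1(\|u_0\|_l+\|\tilde G\|_l)+a_1+C_1t(a_0a_1+a_2).
\end{equation}

Now let $f_1=0$, and let $f_{n+1}\ge0$ solve $(\T+Lf_n)f_{n+1}=Q^+(f_n,f_n)$ with the data $f_0$ and \eqref{BC}. Put $F=2C_1(\|f_0\|_k+\|G\|_k)+1$. By \eqref{barrier} and \eqref{linear}, we have $\|f_n(t)\|_k\le F$ for all $n$ and all $t\le\tau=c/F$, if $c$ is small. The differences $u_n=f_n-f_{n-1}$ satisfy
\begin{equation}\label{difference}
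(\T+Lf_n)u_{n+1}=2Q_1(f_n,u_n)+2Q_1(u_n,f_{n-1})+Q_2(f_n+f_{n-1},u_n)-f_nLu_n .
\end{equation}
We apply Lemma \ref{pointwise} with $l=k-2$ to the first and third terms, and with $l=k$ to the second. The right side is then bounded in absolute value by
\[
\br v^{2-k}\|u_n\|_{k-2}\big(\tfrac14Lf_n+CF\big).
\]
By \eqref{linear}, $\sup_{t\le\tau}\|u_{n+1}\|_{k-2}\le\frac12\sup_{t\le\tau}\|u_n\|_{k-2}$ if $c$ is small. Hence $f_n$ converges to a solution on $[0,\tau]$. The same estimate for the difference of two solutions proves uniqueness, and uniqueness implies symmetry. The last assertion holds because $\tau$ depends only on $F$.
\end{proof}

Next we record what the entropy controls. Following \cite{Zhu}, we compare $f$ with a wider Maxwellian:
\[
\mu_1(v)=e^2c_0e^{-\beta|v|^2/2},\qquad f^\sharp=f\,\one_{\{f>\mu_1\}}.
\]
The wall is treated by the usual combination of the entropy and momentum balances; see \cite{AC,Mis}.

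\begin{lemma}\label{entropy}
For every finite $T\le T_*$,
\[
\sup_{t<T}\int_\Omega\int_{\R^3}f^\sharp\big(\br v^2+\log_+f\big)\,dvdx<\infty .
\]
\end{lemma}

\begin{proof}
On $\{f>\mu_1\}$ we have $\log(f/\mu)\ge2+\beta|v|^2/2$ and $\eta\ge\frac12f\log(f/\mu)$. It is therefore enough to bound $H(t)=H(f(t))$. We will use Young's inequality
\begin{equation}\label{young}
f\phi\le\eta+\mu(e^\phi-1).
\end{equation}

\emph{Step 1: entropy flux at the wall.} Jensen's inequality gives
\[
\int_{v_r<0}\eta|v_r|\,dv\ge j\log j-Cj .
\]
On $\Gamma_+$ we have $f\le C(j+1)\br v^{-k}$ and $\int_{v_r>0}fv_r\,dv\le j+C$. Hence
\[
\int_{v_r>0}\eta v_r\,dv\le(j+C)\log\big(C(j+1)\big)+C(j+1)\le j\log j+C(j+1).
\]
The net inflow of $\eta$ is thus at most $C(j+1)$.

\emph{Step 2: entropy balance.} We have
\[
\T\eta=\big(Q^+(f,f)-fLf\big)\log(f/\mu)+\beta'v_r(f-\mu).
\]
The first term has a nonpositive integral in $v$, by the $H$-theorem. (As usual, one first replaces $f$ by $f+\epsilon\mu$ in $\eta$, and then lets $\epsilon\to0$.) The second term is present only if $\beta'>0$. In that case \eqref{young} bounds it by $\eta$ plus a fixed integrable function.

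Apply \eqref{green} to $\chi\eta$, where $\chi=e^{-|x|/n}$. On a compact subinterval of $[0,T_*)$ we have $\eta\le C'\br x\br v^{2-k}$, with $C'$ depending on $\sup\|f\|_k$. Splitting at $|v|=n$ gives
\[
\iint|\bar v\cdot\nabla\chi|\,\eta\le\iint\chi\eta+CC'n^{d+6-k}.
\]
We use Gronwall's inequality and let $n\to\infty$, which removes $C'$. The result is
\begin{equation}\label{Hj}
H(t)\le C+C\int_0^tj\,dt',\qquad t<T .
\end{equation}
This finishes the proof if $\Omega=\R^d$.

\emph{Step 3: the wall flux.} Let $0\le\zeta(x)\le1$ be smooth, compactly supported and equal to $1$ on the wall. Collisions conserve mass and momentum. Green's identity for $\zeta f$ therefore controls $(1-\kappa_0)\int j\,dt'$, and the one for $\zeta v_rf$ controls $\int_{v_r>0}Mv_r^2\,dv\int j\,dt'$. At least one of the two coefficients is positive, so
\[
\int_0^tj\,dt'\le C+C\iint\zeta|v|f(t)+C\int_0^t\int_{\operatorname{supp}\zeta}m_2[f]\,dxdt' .
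\]
Apply \eqref{young} with $\phi=|v|/\epsilon$ and with $\phi=\beta\br v^2/2$. The right side is then at most $C_\epsilon+C\epsilon H(t)+C\int_0^tH\,dt'$. We insert this in \eqref{Hj}, choose $\epsilon$ small, and use Gronwall's inequality.
\end{proof}

\section{Estimates of the gain term}\label{sgain}

In this section $f\ge0$ is a function of $v$ alone, and the equation plays no role. We fix $q=8$ and $q'=8/7$. For an exponent $s\ge12$, to be chosen below, we put
\[
g=\br v^sf,\qquad g_1=\br v^s\mu_1,\qquad\A=\{v:f>\mu_1\},\qquad W=\br v^sg^{q-1}\one_\A .
\]
Thus $fW=g^q\one_\A$. We also define
\[
Y=\int fW\,dv,\qquad D=\int fW\,Lf\,dv,\qquad E=\int_\A f\br v^2\,dv .
\]

\subsection{Integration of $Q^+$ along rays}
For a collision $(v,w,\sigma)$ let
\[
\xi=\frac{v-w}{|v-w|},\qquad\omega=\frac{v'-w}{|v'-w|},\qquad c=\xi\cdot\omega .
\]
Then $|v'-w|=c|v-w|$ and $|v'-v|=\sqrt{1-c^2}\,|v-w|$. For fixed $\xi$ we have $\sigma=2c\omega-\xi$, and $d\sigma=4c\,d\omega$ on the hemisphere $c>0$.

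\begin{lemma}\label{rays}
Let $P\subset\R^3\times\R^3$, and let $\chi(\xi,\omega)\ge0$. Then
\begin{multline*}
\int_{P\times\Sp^2}B\,f(w)g(v)\,(g\one_\A)(v')^{q-1}\chi\,d\sigma dvdw\\
\le C_b\|c^{-4}\chi\|_{L^q}\Big(\int_Pf(w)g(v)^q|v-w|^\gamma\,dvdw\Big)^{1/q}D^{1/q'}.
\end{multline*}
The norm is taken over $\{(\xi,\omega)\in\Sp^2\times\Sp^2:c>0\}$, and $C_b$ depends only on $\|b\|_{L^\infty}$.
\end{lemma}

\begin{proof}
Fix $w$, and write $v=w+r\xi$ and $v'=w+rc\omega$. Define
\begin{align*}
U_1(\xi)^q&=\int_0^\infty g(w+r\xi)^q\,\one_P(w+r\xi,w)\,r^{2+\gamma}dr,\\
U_2(\omega)^q&=\int_0^\infty(g\one_\A)(w+r\omega)^q\,r^{2+\gamma}dr .
\end{align*}
By H\"older's inequality in $r$, the integral in $(v,\sigma)$ is at most
\[
4\|b\|_{L^\infty}\iint_{c>0}U_1(\xi)U_2(\omega)^{q-1}c^{1-(3+\gamma)/q'}\chi\,d\xi d\omega .
\]
The power of $c$ is bounded by $c^{-4}$. Since $q'\le q$, H\"older's inequality on $\Sp^2\times\Sp^2$ bounds this expression by $C_b\|c^{-4}\chi\|_{L^q}\|U_1\|_{L^q}\|U_2\|_{L^q}^{q-1}$. Finally we apply H\"older's inequality with respect to $f(w)dw$, and use $\int f(w)\|U_2\|_{L^q}^q\,dw=D$.
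\end{proof}

\subsection{Reduction of $Q^+$ to transversal collisions}
For $0<\delta<1$ and a unit vector $e\in\R^3$, let
\begin{align*}
K(v,w)&=\min\{\br v,\br w\}^{\gamma-1}\,\one_{\{\delta\le\br v/\br w\le1/\delta\}},\\
I&=\iint f(v)f(w)\min\{W(v),W(w)\}\,K(v,w)\,|(v-w)\cdot e|\,dvdw .
\end{align*}

\begin{proposition}\label{gain}
There is an $s\ge12$, depending only on $\|b\|_{L^\infty}$, with the following property. For every $A\ge1$ there are $\delta$ and $C_*$, independent of $f$ and $e$, such that
\begin{equation}\label{gain1}
\int\varphi W\,Q^+(f,f)\,dv\le\tfrac12D+C_*(I+Y+E)
\end{equation}
whenever $0\le\varphi(v)\le2+A\br v^{-1}$. Moreover,
\begin{equation}\label{gain2}
\int W\,Q^+(f,f)\,dv\le C_*(D+Y+E).
\end{equation}
\end{proposition}

\begin{proof}
By the pre-post collisional change of variables, the left side of \eqref{gain1} equals
\begin{equation}\label{weak}
\int B\,f(v)f(w)\,\varphi(v')W(v')\,d\sigma dvdw .
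\end{equation}
If neither $v$ nor $w$ lies in $\A$, then $f(v)f(w)\le\mu_1(v)\mu_1(w)$. Since $Q^+(\mu_1,\mu_1)=\mu_1L\mu_1$, these pairs contribute at most
\[
C\int_\A g^{q-1}\br v^2g_1\,dv\le C\int_\A\big(g^q+g\,(\br v^2g_1)^{q-1}\big)dv\le C(Y+E).
\]
Let $P_0$ be the set of the remaining pairs. If $(v,w)\in P_0$ and $v\notin\A$, then $g(v)\le g_1(v)$ and $w\in\A$. Therefore
\begin{equation}\label{P0}
\int_{P_0}f(w)g(v)^q|v-w|^\gamma\,dvdw\le D+CE .
\end{equation}
The integrand of \eqref{weak} can be written as
\[
B\,f(w)g(v)\,(g\one_\A)(v')^{q-1}\,\Theta,\qquad\Theta=\varphi(v')\frac{\br{v'}^s}{\br v^s}.
\]

Because $b$ is even, this integrand is invariant under the exchange of $v$ and $w$ at fixed $\sigma$. Note that the exchange does not move $v'$. Let $0<\kappa\le1/2$, and define the following subsets of $P_0\times\Sp^2$. First,
\[
\Sigma_1=\{|v'-v|\le\kappa|v-w|,\ \br{v'}\le2\br v\}.
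\]
Its image under the exchange is $\tilde\Sigma_1=\{c\le\kappa,\ \br{v'}\le2\br w\}$. Next,
\begin{align*}
\Sigma_2&=\{\br w<\delta\br v\}\setminus\tilde\Sigma_1,\\
\Sigma_3&=\{\delta\le\br v/\br w\le1/\delta,\ W(v)\le W(w)\}\setminus\tilde\Sigma_1 .
\end{align*}
These three sets and their images cover $P_0\times\Sp^2$. It is thus enough to estimate the integrals over $\Sigma_1$, $\Sigma_2$ and $\Sigma_3$. On each of them we bound $\Theta$ by a function $\chi(\xi,\omega)$ and use Lemma \ref{rays}.

\emph{Grazing collisions.} On $\Sigma_1$ we may take $\chi=2^s(2+A)\one_{\{c^2\ge1-\kappa^2\}}$. Then $\|c^{-4}\chi\|_{L^q}\le C_{s,A}\kappa^{2/q}$.

\emph{Collisions with a much slower particle.} We require $\delta$ to be so small that
\begin{equation}\label{delta}
(1+2\delta/\kappa)^s\le2,\qquad A\delta\le1 .
\end{equation}
On $\Sigma_2$ we have $\br{v'}\le\br w+c(1+\delta)\br v$ and $\br v>1/\delta$. If $c>\kappa$, it follows that $\br{v'}\le c(1+2\delta/\kappa)\br v$, and so
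\[
\Theta\le2\frac{\br{v'}^s}{\br v^s}+A\delta\frac{\br{v'}^{s-1}}{\br v^{s-1}}\le6c^{s-1}.
\]
If $c\le\kappa$, then $\br{v'}>2\br w$, because we are outside $\tilde\Sigma_1$. Hence $\br{v'}\le4c\br v$ and $\Theta\le(2+A)(4c)^s$. On $\Sigma_2$ we may therefore take a $\chi$ with
\[
\|c^{-4}\chi\|_{L^q}\le C_2s^{-1/q}+C_{s,A}\kappa,
\]
where $C_2$ is an absolute constant.

\emph{Collisions at comparable speeds.} On $\Sigma_3$ we have $|v-w|\le2\br w/\delta$. If $c\le c_1=\min\{\kappa,\delta/2\}$, then $\br{v'}\le2\br w$, and the collision would lie in $\tilde\Sigma_1$. So $c>c_1$ on $\Sigma_3$. Also $\br{v'}\le2\br v/\delta$. Hence $\Theta\le C\one_{\{c>c_1\}}$, with $C$ depending on $s$, $A$ and $\delta$.

Let $0<\alpha<1$. On the part of $\Sigma_3$ where $|\xi\cdot e|\le\alpha$ we obtain $\|c^{-4}\chi\|_{L^q}\le C_{s,A,\kappa,\delta}\,\alpha^{1/q}$. On the other part we use Lemma \ref{rays} with
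\[
P=\{(v,w)\in P_0:\ \delta\le\br v/\br w\le1/\delta,\ W(v)\le W(w),\ |\xi\cdot e|>\alpha\}.
\]
Since $\gamma\ge1$, we have $|v-w|^\gamma\le CK(v,w)|(v-w)\cdot e|$ on $P$. If moreover $v\in\A$, then $g(v)^q=f(v)\min\{W(v),W(w)\}$. The pairs with $v\notin\A$ are treated as in \eqref{P0}. Thus
\begin{equation}\label{PI}
\int_Pf(w)g(v)^q|v-w|^\gamma\,dvdw\le C(I+E).
\end{equation}

\emph{Conclusion.} We have bounded \eqref{weak} by
\begin{multline*}
2C_b\big(C_2s^{-1/q}+C_{s,A}\kappa^{2/q}+C_{s,A,\kappa,\delta}\,\alpha^{1/q}\big)(D+CE)\\
+C(I+E)^{1/q}D^{1/q'}+C(Y+E).
\end{multline*}
We choose $s$ first, independently of $A$. We then choose $\kappa$, then $\delta$ subject to \eqref{delta}, and then $\alpha$, so that the coefficient of $D+CE$ is at most $1/4$. Young's inequality now gives \eqref{gain1}. Using \eqref{P0} in place of \eqref{PI} gives \eqref{gain2}.
\end{proof}

From now on $s$ is the exponent of Proposition \ref{gain}, and we increase $k_0$ so that $k_0\ge2s$.

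\subsection{Pointwise estimate of $Q^+$}
The last lemma of this section converts integrability into a pointwise bound.

\begin{lemma}\label{sup}
For every $v$ we have $Q^+(f,f)(v)\le C\br v^{-8}\|g\|_{L^q(\R^3)}^2$.
\end{lemma}

\begin{proof}
We have $\br v\le\br{v'}\br{w'}$ and $|v'-w'|^{\gamma-1}\le2\br{v'}\br{w'}$. Let
\[
U(\omega)=\int_0^\infty\br{v+r\omega}^9f(v+r\omega)\,r\,dr .
\]
In polar coordinates about $v$, Lemma \ref{carleman} gives
\[
\br v^8Q^+(f,f)(v)\le C\int_{\Sp^2}\int_{\omega\perp\omega'}U(\omega)U(\omega')\,d\omega d\omega'\le C\int_{\Sp^2}U^2\,d\omega .
\]
The second step uses the symmetry of the measure on orthogonal pairs. Since $\int_\R\br{v+r\omega}^{-2}dr\le\pi$, the Cauchy--Schwarz inequality bounds the last integral by $\pi\|\br\cdot^{10}f\|_{L^2}^2$. This is at most $C\|g\|^2_{L^q}$, because $s\ge12$.
\end{proof}

\section{Estimates of the solutions}\label{ssol}

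In this section $f$ is the maximal solution, and $T\le T_*$ is finite. The quantities $Y,D,E,I$ become functions of $(t,x)$. In $I$ we choose $e=x/|x|$, so that $(v-w)\cdot e=v_r-w_r$. By Lemma \ref{entropy},
\begin{equation}\label{Ebound}
\sup_{t<T}\int_\Omega E\,dx<\infty .
\end{equation}

We begin with the count of crossings. It is a radial version of the interaction estimate of Bony \cite{Bony} and Cercignani \cite{Cer}.

\begin{lemma}\label{crossing}
Given $R,\delta,\epsilon>0$, there is a $\tau>0$ with the following property. Let $0\le t_0<t_1<T$ with $t_1-t_0\le\tau$. Let $0\le h\le f^\sharp$ be symmetric and absolutely continuous on characteristics, with $\T h\le S$ and $S\ge0$. Then
\begin{multline*}
\int_{t_0}^{t_1}\int_{\Omega\cap\{|x|\ge R\}}\iint h(t,x,v)h(t,x,w)\,K\,|v_r-w_r|\,dvdwdxdt\\
\le\epsilon\Big[\iint h(t_0)+\int_{t_0}^{t_1}\Big(\iint S+\int_{\Gamma_+}h\Big)dt\Big].
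\end{multline*}
\end{lemma}

\begin{proof}
Denote the bracket by $[h]$, and extend $h$ by zero outside $\overline\Omega$. Let $J=[r_1,r_2)$ with $0<r_1<r_2\le\infty$. For $\lambda>0$ define
\[
p_\lambda(x,v,y,w)=K(v,w)\,|x\cdot\bar v-y\cdot\bar w|\,\frac1\lambda\one_{\{||x|^2-|y|^2|\le\lambda\}}\one_{\{|x|,|y|\in J\}},
\]
and
\[
V(t,x,v,y,w)=\int_0^{t_1-t}p_\lambda(x+t'\bar v,v,y+t'\bar w,w)\,dt' .
\]
The function $\Delta(t')=|x+t'\bar v|^2-|y+t'\bar w|^2$ is a polynomial of degree at most two, so it has at most two intervals of monotonicity. Consequently
\[
V\le\frac K{2\lambda}\int_\R|\Delta'|\one_{\{|\Delta|\le\lambda\}}\,dt'\le2K\le2\br w .
\]
If $V\ne0$ and $t\ge t_0$, then the two radii come within $\sqrt\lambda$ of each other, inside $J$, in time at most $\tau$. Also $|v|\le\br w/\delta$ on the support of $K$. So $V\neq0$ implies
\begin{equation}\label{support}
\big||y|-|x|\big|\le\sqrt\lambda+2\tau\br w/\delta,\qquad|y|\le r_2+\tau|w| .
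\end{equation}
Put
\[
m_J=\sup_{t_0\le t\le t_1}\ \sup_{x,v}\iint V(t,x,v,y,w)f^\sharp(t,y,w)\,dydw .
\]

The function $V$ is symmetric in the two particles. Its derivative along their joint free motion is $-p_\lambda$. We integrate the derivative of $V\,h(t,x,v)h(t,y,w)$ along this motion, exactly as in \eqref{green}. A trajectory of the pair starts either at time $t_0$, or when one of the two particles leaves the wall. This gives
\begin{equation}\label{pair}
\int_{t_0}^{t_1}\int p_\lambda\,h(t,x,v)h(t,y,w)\,dxdvdydw\,dt\le2m_J[h].
\end{equation}

Next we let $\lambda\to0$. The weight $p_\lambda$ is invariant under a rotation of either particle separately. By the symmetry of $h$, the inner integral in \eqref{pair} therefore equals
\begin{multline*}
|\Sp^{d-1}|^2\iint_{J\times J}(rr')^{d-1}\frac{\one_{\{|r^2-r'^2|\le\lambda\}}}\lambda\\
\times\iint h(t,re_1,v)h(t,r'e_1,w)\,K\,|rv_1-r'w_1|\,dvdw\,dr'dr .
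\end{multline*}
For fixed $r$, the variable $r'$ ranges over an interval about $r$ of length $(1+o(1))\lambda/r$. By Lebesgue's differentiation theorem and Fatou's lemma,
\begin{equation}\label{shell}
\int_{t_0}^{t_1}\int_{|x|\in J}\iint h(v)h(w)K|v_r-w_r|\le Cr_1^{1-d}\,[h]\,\limsup_{\lambda\to0}m_J .
\end{equation}

By Lemma \ref{entropy}, $m_J$ is bounded independently of $J$, $\lambda$ and $\tau$. We can thus choose $R_1>R$ so large that, for $J=[R_1,\infty)$, the right side of \eqref{shell} is at most $\epsilon[h]/2$.

Now let $J=[R,R_1)$. The velocities $|w|\ge n$ contribute at most $C/n$ to $m_J$. For fixed $n$, consider the set of $(y,w)$ with $|w|\le n$ which satisfy \eqref{support}. Its measure tends to zero as $\tau,\lambda\to0$, uniformly in $x$. The functions $f^\sharp(t)$, $t<T$, are equi-integrable by Lemma \ref{entropy}. Hence $m_J\to0$ as $\tau,\lambda\to0$, uniformly in $t_0$. For small $\tau$ this shell also contributes at most $\epsilon[h]/2$.
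\end{proof}

We can now propagate the $L^q$ norm. Define
\[
\Phi=(g^q-g_1^q)_+,\qquad Z(t)=\iint\Phi\,dvdx,\qquad N(t)=\int_\Omega D\,dx+\int_{\Gamma_+}g^q .
\]

\begin{proposition}\label{Lq}
Assume one of the following.
\begin{enumerate}
\item[(a)] $\Omega=\{|x|>R_0\}$.
\item[(b)] $\Omega=\R^d$, and for some $R>0$ and some $a\in L^1(0,R)$ we have $m_{\gamma-1}(t,r)\le a(r)$ for almost all $t<T$, $r<R$.
\item[(c)] $\Omega=\R^d$, and for some $R>0$ and some $a\in L^1(0,T)$ we have $m_\gamma(t,r)\le a(t)$ for almost all $t<T$, $r<R$.
\end{enumerate}
Then $\sup_{t<T}Z(t)<\infty$.
\end{proposition}

\begin{proof}
Since $k\ge2s$, we have $\br v^2fW\le\|f\|_k^{q-1}f^\sharp$. So $Z$ and $N$ are bounded on compact subintervals of $[0,T)$, which justifies the absorptions below. Further, $fW=\Phi+g_1^q\one_\A$, and $g_1^q\le Cf$ on $\A$. With \eqref{Ebound} this gives
\begin{equation}\label{YZ}
\int_\Omega(Y+E)\,dx\le C(Z+1).
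\end{equation}

\emph{Step 1: choice of the multiplier.} We claim that there are $R,\delta>0$ and $\theta\in L^1(0,T)$ such that, for $0\le t_0<t_1<T$,
\begin{equation}\label{step1}
Z(t_1)+\int_{t_0}^{t_1}N\,dt\le CZ(t_0)+\int_{t_0}^{t_1}\theta\,(Z+1)\,dt+C\int_{t_0}^{t_1}\int_{|x|\ge R}I\,dxdt .
\end{equation}
Along characteristics, $\T\Phi=qW(Q^+(f,f)-fLf)$. If $1\le\varphi(x,v)\le2+A\br v^{-1}$, then \eqref{gain1} yields
\begin{equation}\label{local.balance}
\int\T(\varphi\Phi)\,dv\le\int\Phi\,\T\varphi\,dv-D+qC_*(I+Y+E).
\end{equation}
In each case we apply \eqref{green} to $\varphi\Phi$ with a suitable $\varphi$, and use \eqref{YZ} and \eqref{local.balance}.

In case (a) let $R=R_0$. With $\zeta$ as in the proof of Lemma \ref{entropy}, take
\[
\varphi=1+A\,\zeta(x)\frac{\max\{-v_r,0\}}{\br v^2}.
\]
Multipliers of this kind are common in kinetic boundary problems; see for instance \cite{Med}. We have $|\T\varphi|\le CA$, and $\varphi=1$ on $\Gamma_+$. By \eqref{BC} and H\"older's inequality,
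\[
\int_{\Gamma_+}g^q\le C(j^q+1)\le C_3\Big(\int_{\Gamma_-}\frac{|v_r|}{\br v^2}\Phi+1\Big),
\]
where $C_3\ge1$ does not depend on $A$. With $A=2C_3$ we obtain
\[
\int_{\Gamma_-}\varphi\Phi-\int_{\Gamma_+}\varphi\Phi\ge\int_{\Gamma_+}g^q-2C_3 .
\]
This proves \eqref{step1} in case (a).

In case (b) let $A=1$, and take $a\ge0$. We use $|v_r-w_r|\le|v_r|+|w_r|$ and the symmetry of the integrand of $I$. For almost all $(t,x)$ with $|x|<R$,
\begin{equation}\label{Icentre}
I\le2m_{\gamma-1}\int fW|v_r|\,dv\le2a(|x|)\Big(\int\Phi|v_r|\,dv+C\Big).
\end{equation}
Decrease $R$ until $4qC_*\int_0^Ra\,dr\le1$, and set $a=0$ on $[R,\infty)$. With $r(t')=|x+t'\bar v|$, define
\[
\varphi(x,v)=1+2qC_*\int_0^\infty a(r(t'))\,|\dot r(t')|\,dt' .
\]
The function $r(t')$ has at most two intervals of monotonicity, so $1\le\varphi\le2$. Along characteristics, $\T\varphi=-2qC_*a(|x|)|v_r|$. By \eqref{Icentre}, for $|x|<R$ we have
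\[
\int\Phi\,\T\varphi\,dv+qC_*I\le Ca(|x|).
\]
The right side is integrable in $x$, and \eqref{step1} follows.

In case (c) let $A=1$ and $\varphi=1$. Since $K|v-w|\le C\br w^\gamma$, we have $I\le Cm_\gamma Y\le Ca(t)Y$ for $|x|<R$. This gives \eqref{step1} with $\theta=C(1+a)$.

\emph{Step 2: decomposition into level sets.} For $\lambda>0$ let
\[
\ell_\lambda(v)=\max\big\{\mu_1(v),\ (\lambda\br v^{-qs})^{1/(q-1)}\big\},\qquad h_\lambda=(f-\ell_\lambda)_+ .
\]
Then $\{f>\ell_\lambda\}=\{W>\lambda\}$. The function $h_\lambda$ is symmetric, and
\begin{equation}\label{levels}
0\le h_\lambda\le f\one_{\{W>\lambda\}}\le f^\sharp,\qquad\T h_\lambda\le Q^+(f,f)\one_{\{W>\lambda\}}.
\end{equation}

Only pairs $v,w\in\A$ contribute to $I$. If $f(v)\le2\mu_1(v)$, then $f(v)W(v)\le(2g_1(v))^q$, so these pairs contribute at most $CE$. The same holds if $f(w)\le2\mu_1(w)$. For the other pairs, $f>2\ell_\lambda$ at both $v$ and $w$ whenever $2^{q-1}\lambda<\min\{W(v),W(w)\}$. For such $\lambda$ we have $f(v)f(w)\le4h_\lambda(v)h_\lambda(w)$. Therefore
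\[
I\le CE+2^{q+1}\int_0^\infty\iint h_\lambda(v)h_\lambda(w)K|v_r-w_r|\,dvdw\,d\lambda .
\]
We apply Lemma \ref{crossing} to each $h_\lambda$. The time step $\tau$ does not depend on $\lambda$, and we may assume $\tau\le1$. By \eqref{levels},
\[
\int_0^\infty[h_\lambda]\,d\lambda\le\iint fW(t_0)+\int_{t_0}^{t_1}\Big(\iint WQ^+(f,f)+\int_{\Gamma_+}g^q\Big)dt .
\]
Using \eqref{gain2}, \eqref{Ebound} and \eqref{YZ}, we conclude that for $t_1-t_0\le\tau$,
\[
\int_{t_0}^{t_1}\int_{|x|\ge R}I\,dxdt\le C+C\epsilon\Big(Z(t_0)+1+\int_{t_0}^{t_1}(N+Z)\,dt\Big).
\]
The constants here and in \eqref{step1} do not depend on $\epsilon$. We fix $\epsilon$ so small that the term containing $N$ is absorbed by the left side of \eqref{step1}. Gronwall's inequality then gives $Z(t_1)\le C(Z(t_0)+1)$ whenever $t_1-t_0\le\tau$. Finitely many such steps cover $[0,T)$.
\end{proof}

\section{Propagation of the polynomial upper bound}\label{supper}

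It remains to pass from the $L^q$ bound to the weighted supremum norm. This step does not use the symmetry.

\begin{proposition}\label{upgrade}
Let $T\le T_*$ be finite. If $\sup_{t<T}Z(t)<\infty$, then $\sup_{t<T}\|f(t)\|_k<\infty$.
\end{proposition}

\begin{proof}
Let $\Pi(t,x)=(\int\Phi\,dv)^{1/4}$, extended by zero outside $\overline\Omega$. Then $\|\Pi(t)\|_{L^4(\R^d)}^4=Z(t)$. Since $q=8$ and $g^q\le\Phi+g_1^q$, Lemma \ref{sup} gives
\[
Q^+(f,f)(t,x,v)\le C\br v^{-8}\big(1+\Pi(t,x)\big).
\]
We use H\"older's inequality in $\bar v$, after integrating out $v_3$ if $d=2$. For every $t<T$ and every $x$ we find
\begin{equation}\label{dispersion}
\int\br v^2\int_0^{t\wedge t_b}Q^+(f,f)(t-\tau,x-\tau\bar v,v)\,d\tau dv\le C\int_0^T(1+\tau^{-d/4})\,d\tau<\infty .
\end{equation}
Recall that $t_b=\infty$ on $\Gamma_-$. So \eqref{duhamel} and \eqref{dispersion} show that $j$ is bounded on $[0,T)$. By \eqref{BC}, it follows that $f^{\rm in}\le C\br v^{-k}$ on every characteristic. A second use of \eqref{duhamel} and \eqref{dispersion} shows that $m_2[f]$ is bounded on $[0,T)\times\overline\Omega$.

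Let $F(t)=\sup_{t'\le t}\|f(t')\|_k$. We insert \eqref{barrier} in \eqref{duhamel}, with $\nu=Lf$. Since $m_\gamma\le m_2$ and $\int\nu e^{-\int\nu}d\tau\le1$, we obtain
\[
F(t)\le C+\tfrac14F(t)+C\int_0^tF(t')\,dt' .
\]
Gronwall's inequality bounds $F$ on $[0,T)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{centre} and \ref{exterior}]
Suppose that $T_*<\infty$, and take $T=T_*$. In the exterior case, hypothesis (a) of Proposition \ref{Lq} holds. If $\Omega=\R^d$ and one of the integrals in \eqref{crit} is finite for some $R$, then (b) or (c) holds. In each of these situations, Propositions \ref{Lq} and \ref{upgrade} show that $\|f(t)\|_k$ is bounded on $[0,T_*)$. This contradicts Proposition \ref{local}.
\end{proof}

\section{Propagation of the Maxwellian upper bound}\label{smax}

We use the observation that the product of $f$ with an exponential of the energy satisfies a differential inequality with the same gain operator, so that a polynomial estimate can be applied to it. Jang, Strain and Yun \cite{JSY} argue in this way for the homogeneous relativistic equation. Here no lower bound on $Lf$ is available, and we compensate by letting the exponent decrease in time.

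\begin{proof}[Proof of Theorem \ref{maxwell}]
In this proof constants may depend on $\sup_{t\le T}\|f(t)\|_k$. Let $f_1=0$, and let $f_{n+1}$ solve
\[
(\T+Lf)f_{n+1}=Q^+(f_n,f_n),
\]
with the same initial values and the same values on $\Gamma_+$ as $f$. Then $f_n$ increases to a limit $f_\infty\le f$. The difference $u=f-f_\infty$ has zero data, and
\[
(\T+Lf)u=2Q_1(f,u)+2Q_1(u,f_\infty)+Q_2(f+f_\infty,u).
\]
Estimating the right side as in \eqref{difference} and using Gronwall's inequality, we get $u=0$. It is therefore enough to bound $f_n$ uniformly in $n$.

Let $\alpha(t)=\alpha_1e^{-\Lambda t}$ with $0<\alpha_1\le\alpha_0/2$, and put $h_n=f_ne^{\alpha(t)\br v^2}$. Since $\br v^2\le\br{v'}^2+\br{w'}^2$,
\[
(\T+\nu)h_{n+1}\le Q^+(h_n,h_n),\qquad\nu=Lf+\Lambda\alpha\br v^2 .
\]
The data of $h_{n+1}$ are at most $U_0\br v^{-k}$, with $U_0$ independent of $n$, $\alpha_1$ and $\Lambda$. Set
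\[
\Lambda_0=8C_k\big(\sup m_\gamma[f]+1\big),\qquad U(t)=2U_0e^{\Lambda_0t}.
\]
Assume inductively that $\|h_n(t)\|_k\le U(t)$ on $[0,T]$. From $0\le h_n-f_n\le\alpha\br v^2h_n$ we get
\[
Lh_n\le Lf+C_4U(T)\alpha\br v^2,\qquad m_\gamma[h_n]\le m_\gamma[f]+C_4U(T)\alpha,
\]
with an absolute constant $C_4$. Choose $\Lambda=C_4U(T)$ and $\alpha_1\le1/\Lambda$. Then \eqref{barrier} gives
\[
\br v^kQ^+(h_n,h_n)\le\tfrac14U(t)(\nu+\Lambda_0).
\]
By \eqref{duhamel}, $\|h_{n+1}(t)\|_k\le U_0+\frac14U(t)+\frac14U(t)\le U(t)$, which closes the induction. Letting $n\to\infty$, we obtain $f\le U(T)e^{-\alpha(T)|v|^2}$ on $[0,T]$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACG} R. Alonso, E. Carneiro, and I. M. Gamba, \emph{Convolution inequalities for the Boltzmann collision operator}, Comm. Math. Phys. \textbf{298} (2010), 293--322.

\bibitem{Ark} L. Arkeryd, \emph{$L^\infty$ estimates for the space-homogeneous Boltzmann equation}, J. Statist. Phys. \textbf{31} (1983), 347--361.

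\bibitem{AC} L. Arkeryd and C. Cercignani, \emph{A global existence theorem for the initial-boundary-value problem for the Boltzmann equation when the boundaries are not isothermal}, Arch. Rational Mech. Anal. \textbf{125} (1993), 271--287.

\bibitem{AN} L. Arkeryd and A. Nouri, \emph{A large data existence result for the stationary Boltzmann equation in a cylindrical geometry}, Ark. Mat. \textbf{43} (2005), 29--50.

\bibitem{BCGJVY} J. Bedrossian, J. Chen, M. P. Gualdani, S. Ji, V. Vicol, and J. Yang, \emph{Finite time singularities in the Landau equation with very hard potentials}, 2026, arXiv:2602.05981.

\bibitem{BCP} A. Biryuk, W. Craig, and V. Panferov, \emph{Strong solutions of the Boltzmann equation in one spatial dimension}, C. R. Math. Acad. Sci. Paris \textbf{342} (2006), 843--848.

\bibitem{Bony} J.-M. Bony, \emph{Solutions globales born\'ees pour les mod\`eles discrets de l'\'equation de Boltzmann en dimension 1 d'espace}, Journ\'ees \'Equations aux d\'eriv\'ees partielles (1987), Exp. XVI.

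\bibitem{Car} T. Carleman, \emph{Probl\`emes math\'ematiques dans la th\'eorie cin\'etique des gaz}, Almqvist \& Wiksells, Uppsala, 1957.

\bibitem{Cer} C. Cercignani, \emph{A remarkable estimate for the solutions of the Boltzmann equation}, Appl. Math. Lett. \textbf{5} (1992), no.~5, 59--62.

\bibitem{DL} R. J. DiPerna and P.-L. Lions, \emph{On the Cauchy problem for Boltzmann equations: global existence and weak stability}, Ann. of Math. (2) \textbf{130} (1989), 321--366.

\bibitem{DWW} R. Duan, W. Wang, and Y. Wang, \emph{The Boltzmann equation for 2D Taylor--Couette flow}, 2025, arXiv:2512.20036.

\bibitem{GPV} I. M. Gamba, V. Panferov, and C. Villani, \emph{Upper Maxwellian bounds for the spatially homogeneous Boltzmann equation}, Arch. Ration. Mech. Anal. \textbf{194} (2009), 253--282.

\bibitem{GHS} W. Golding, C. Henderson, and L. Silvestre, \emph{Pointwise bounds and obstructions to blowup for the Landau and Boltzmann equations}, 2026, arXiv:2605.20426.

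\bibitem{HJKLP} L. He, J.-C. Jiang, J.-I. Kim, D. Lee, and S. Park, \emph{A kinetic concentration criterion for large-data Boltzmann dynamics}, 2026, arXiv:2610.12093.

\bibitem{IS} C. Imbert and L. Silvestre, \emph{Global regularity estimates for the Boltzmann equation without cut-off}, J. Amer. Math. Soc. \textbf{35} (2022), 625--703.

\bibitem{JSY} J. W. Jang, R. M. Strain, and S.-B. Yun, \emph{Propagation of uniform upper bounds for the spatially homogeneous relativistic Boltzmann equation}, Arch. Ration. Mech. Anal. \textbf{241} (2021), 149--186.

\bibitem{JSWZZ} N. Jiang, F. Shao, D. Wei, Z. Zhang, and K. Zhou, \emph{On blow-up for the cut-off Boltzmann equation with very hard potentials}, 2026, arXiv:2611.02970.

\bibitem{Med} R. Medina, \emph{The Boltzmann equation with non-isothermal Maxwell boundary conditions}, 2026, arXiv:2604.13572.

\bibitem{Mis} S. Mischler, \emph{Kinetic equations with Maxwell boundary conditions}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{43} (2010), 719--760.

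\bibitem{MV} C. Mouhot and C. Villani, \emph{Regularity theory for the spatially homogeneous Boltzmann equation with cut-off}, Arch. Ration. Mech. Anal. \textbf{173} (2004), 169--212.

\bibitem{RRS} G. Rein, A. D. Rendall, and J. Schaeffer, \emph{A regularity theorem for solutions of the spherically symmetric Vlasov--Einstein system}, Comm. Math. Phys. \textbf{168} (1995), 467--478.

\bibitem{Wyn} D. Wynter, \emph{Global well-posedness and large data estimates for the 1D Boltzmann equation}, 2023, arXiv:2305.07626.

\bibitem{Zhu} Y. Zhu, \emph{Unconditional pointwise bounds for the hard-sphere Boltzmann equation in space dimension one}, 2026, arXiv:2612.02164.

\end{thebibliography}
\end{document}
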